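\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Prop}[Theorem]{Proposition}
\newtheorem{Rem}[Theorem]{Remark}
\newtheorem{Hyp}[Theorem]{Hypothesis}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\cA{\mathcal A}
\def\cD{\mathcal D}
\def\cM{\mathcal M}
\def\cT{\mathcal T}
\def\Lip{\operatorname{Lip}}

\begin{document}

\title[Dimension of inertial manifolds]
{Dimension of inertial manifolds for the Kuramoto--Sivashinsky equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the semiflow generated by the Kuramoto--Sivashinsky equation
\begin{equation*}
u_t+u_{xxxx}+u_{xx}+uu_x=0
\end{equation*}
on $L$-periodic functions of zero mean has an inertial manifold of dimension at most $CL\log L$. The manifold is a Lipschitz graph over the lowest Fourier modes. No inertial manifold can have dimension less than $L/\pi-2$, so this establishes the conjectured linear growth up to a logarithmic factor. Earlier bounds were powers of $L$ with exponent larger than one. The proof needs no spectral gap condition. It combines the contraction of volumes under the linearized flow with a similarity principle for approximately holomorphic functions of space and time.
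\end{abstract}
\maketitle

\section{Introduction}

The subject of this paper is the Kuramoto--Sivashinsky equation
\begin{equation}\label{ks}
\begin{aligned}
&u_t+u_{xxxx}+u_{xx}+uu_x=0,\qquad (x,t)\in\R\times[0,+\infty[,\\
&u(x+L,t)=u(x,t),\qquad \int_0^Lu(x,t)\,dx=0.
\end{aligned}
\end{equation}
The period $L\geq2\pi$ is the only parameter. Equation (\ref{ks}) generates a semiflow in $L^2$ with a compact global attractor $\cA$ (see \cite{CEES,Tem}). It also has an \emph{inertial manifold}, that is, a finite dimensional, positively invariant Lipschitz manifold which contains $\cA$ and attracts all solutions exponentially \cite{FST}. On such a manifold (\ref{ks}) reduces to a system of ordinary differential equations, and one would like to know how small this system can be. The zero solution has about $L/\pi$ unstable directions, so the dimension grows at least linearly in $L$. Linear growth has long been conjectured to be enough, and computations support this (see e.g. \cite{YT,VC}). Our purpose is to construct an inertial manifold of dimension $O(L\log L)$. This shows that the growth exponent is exactly one. We do not know whether the logarithm can be removed.

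The problem goes back to Foias, Nicolaenko, Sell and Temam \cite{FNST}, who obtained the dimension $O(L^{7/2})$ for odd solutions. The smallest published bound known to us is $O(L^{1.64}(\log L)^{0.2})$, due to Temam and Wang \cite{TW}; see also \cite{JRT}. Such bounds depend on estimates for the size of $\cA$. Size estimates have since been improved by Giacomelli and Otto \cite{GO}, for time averages in \cite{Ot,GJO}, and recently by Ingimarson, Kukavica and Xu \cite{IKX}, who bound the $L^2$-norm by $CL^{5/6}$. However, no size estimate brings the classical spectral gap condition close to the conjecture. Near the wave number $k$ the gaps in the spectrum of $\partial_x^4+\partial_x^2$ are of order $k^3/L$, while the nonlinear term has strength $Mk$ on solutions of amplitude $M$. The gap condition thus requires $k^2\geq CML$, which means at least $cL^{3/2}$ modes even if $M=1$. Below $cL^{4/3}$ modes the gaps are smaller than one. We shall replace the gap condition by
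\begin{equation*}
k^3\geq CM\log^2(kL).
\end{equation*}
At the wave number which we finally use, the gap tends to zero as $L\to\infty$.

Our starting point is the scheme by which Prizzi \cite{Pr}, following \cite{Tem}, estimates the dimension of invariant sets of reaction diffusion equations. The quadratic form of the linearized equation is split into a fixed selfadjoint part, whose trace is bounded below by the min-max principle, and a remainder controlled by one norm of the invariant set. One concludes that volumes of large enough dimension contract. This scheme is insensitive to gaps; in \cite{Pr} the operator may even have essential spectrum. By itself it bounds only the Hausdorff dimension. We show that it also gives the squeezing property, and hence a manifold, once one knows that the linearized equation cannot carry a solution from the low modes entirely into the high ones.

This last fact is the main new point. We observe that the complex envelope of a \emph{real} solution at a large wave number is almost a holomorphic function of $x+it$, and we adapt to it the similarity principle of Carleman, Bers and Vekua \cite{Ve}. That principle was applied to unique continuation for real elliptic equations in \cite{KSW}. Here it takes the place of the zero number, which gives graph representations of attractors for scalar second order equations \cite{Br} but is not available at order four. Other ways around the gap condition are the spatial averaging of Mallet-Paret and Sell \cite{MS} and the multiplicative changes of unknown of Kostianko and Zelik \cite{KZ}. The latter are the closest in spirit to our argument.

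Section 2 fixes the notation and the hypotheses for an equation with a general Lipschitz flux. Section 3 contains the separation of low and high modes. In Section 4 we combine it with the contraction of volumes and construct the manifold. The size estimates quoted above would leave an extra power of $L$ in the result, so in Section 5 we prove the auxiliary bound $|u|\leq C\log L$ on $\cA$. In Section 6 we return to equation (\ref{ks}).

\section{Notation and preliminaries}

Let $X$ be the space of real $L$-periodic functions of zero mean, with the norm $|\cdot|_{L^2}$ of $L^2(0,L)$. Set $D:=-i\partial_x$, $\lambda(\xi):=\xi^4-\xi^2$ and $A:=\lambda(D)=\partial_x^4+\partial_x^2$. The letters $C$ and $c$ denote positive absolute constants. The letter $K$ denotes constants which may depend on $L$ and on the data $f$, $M$, $k$ introduced below.

As usual, the nonlinearity of (\ref{ks}) will be modified outside an absorbing set. We therefore study first the equation
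\begin{equation}\label{prep}
u_t+Au+f(u)_x=0
\end{equation}
under the following assumption.

\begin{Hyp}\label{hyp1}
The function $f\in C^1(\R)$ is bounded, and $|f'|\leq M$, where $M\geq1$.
\end{Hyp}

The map $u\mapsto f(u)_x$ is globally Lipschitz from $X$ to $H^{-1}$. Hence (\ref{prep}) generates a continuous global semiflow $S(t)$ in $X$ (see \cite{He,Tem}), and $S(t)0=0$. We call a real measurable function $a(x,t)$ \emph{admissible} if it is $L$-periodic in $x$ and $|a|\leq M$. The difference of two solutions of (\ref{prep}) solves
\begin{equation}\label{lin}
v_t+Av+(av)_x=0
\end{equation}
with an admissible $a$. The bilinear form of (\ref{lin}) is
\begin{equation*}
\mathfrak a(t;v,\phi):=\int_0^L\left(v_{xx}\phi_{xx}-v_x\phi_x-a(x,t)v\phi_x\right)dx.
\end{equation*}
From $|\phi_x|_{L^2}^2\leq|\phi|_{L^2}|\phi_{xx}|_{L^2}$ and Young's inequality we get
\begin{equation}\label{split}
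\mathfrak a(t;\phi,\phi)\geq\tfrac12|\phi_{xx}|_{L^2}^2-2M^{4/3}|\phi|_{L^2}^2.
\end{equation}
So for each datum in $X$ equation (\ref{lin}) has a unique solution in $C([0,T],X)\cap L^2(0,T;H^2)$, with $v_t\in L^2(0,T;H^{-2})$ (see \cite[Ch. II]{Tem}). It satisfies
\begin{equation}\label{growth}
|v(t)|_{L^2}\leq e^{2M^{4/3}t}|v(0)|_{L^2},\qquad |v(1)|_{L^\infty}\leq K|v(0)|_{L^2}.
\end{equation}
For the second inequality one estimates $|v_x(1)|_{L^2}$ by the variation of constants formula, using $\|\partial_x^je^{-As}\|\leq Cs^{-j/4}$ for $j=1,2$ and $0<s\leq1$.

The other assumption concerns the place where the spectrum is cut. It involves a large absolute constant $C_*$, which is determined in Sections 3 and 4.

\begin{Hyp}\label{hyp2}
We have $k=(2n+1)\pi/L$ for some integer $n\geq1$, and
\begin{equation*}
k^3\geq C_*M\log^2(kL).
\end{equation*}
\end{Hyp}

Let $P$ be the orthogonal projection of $X$ onto the Fourier modes with $|\xi|<k$, and let $Q:=I-P$. Then $N:=\dim PX=2n\leq kL/\pi$.

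\begin{Rem}\label{choice}
If $C_1$ is a large absolute constant, Hypothesis \ref{hyp2} holds for the first odd multiple $k$ of $\pi/L$ above $C_1M^{1/3}\log^{2/3}(ML)$. Indeed, for this $k$ one has $\log(kL)\leq\log(2C_1)+2\log(ML)$.
\end{Rem}

\section{Separation of low and high modes}

Hypothesis \ref{hyp2} is in force in this section. Let $0<\eta\leq1$. A function $v\colon\R\to X$ will be called an \emph{$\eta$-transition} if there are times $t_1<t_2$ and an admissible $a$, vanishing for large $|t|$, such that:
\begin{enumerate}
\item $v$ solves (\ref{lin}) for $t\neq t_1,t_2$, and has one-sided limits at these times with
\begin{equation*}
|v(t_i+)-v(t_i-)|_{L^2}\leq\eta|v(t_i-)|_{L^2},\qquad i=1,2;
\end{equation*}
\item $v(t)\in PX$ for $t$ near $-\infty$, and $v(t)\in QX$ for $t$ near $+\infty$.
\end{enumerate}

\begin{Prop}\label{nocross}
There is $\eta\in\,]0,1]$, depending only on $L$, $M$ and $k$, such that every $\eta$-transition vanishes identically.
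\end{Prop}

The proof takes the rest of the section. We shall choose absolute constants $\theta$, $\sigma$, $R_0$, $C_*$, in this order, and then $\eta$. Set
\begin{equation*}
R:=R_0\log(kL),\qquad \ell:=2kL/R,
\end{equation*}
where $R_0\geq2$. Since $k^3\geq C_*$, by taking $C_*\geq R_0^2$ large we ensure that
\begin{equation}\label{param}
k\geq2,\qquad \ell\geq8,\qquad R\geq R_0\log\ell,\qquad M/\lambda'(k)\leq R^{-2}.
\end{equation}

Let $v$ be an $\eta$-transition. We define
\begin{equation*}
w(x,t):=e^{\lambda(k)t'}v(x',t'),\qquad x'=\frac{Rx}{k},\quad t'=\frac{Rt}{k\lambda'(k)},
\end{equation*}
and keep the names $t_1,t_2$ for the rescaled jump times. In the sense of distributions,
\begin{equation}\label{weq}
w_t+p(D)w+(\tilde aw)_x=\sum_{i=1}^2J_i(x)\,\delta(t-t_i),\qquad|\tilde a|\leq R^{-2},
\end{equation}
where $\tilde a=a/\lambda'(k)$, the $J_i$ are the jumps of $w$, and
\begin{equation*}
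p(\xi)=\frac{(\xi^2-R^2)(\xi^2+(1-k^{-2})R^2)}{(4-2k^{-2})R^3}.
\end{equation*}
With $q(\xi):=(1+|\xi|/R)^3$ we have
\begin{equation}\label{symbol}
|p(\xi)|\geq c\,\bigl||\xi|-R\bigr|\,q(\xi),\qquad|p^{(j)}(\xi)|\leq Cq(\xi),\quad 1\leq j\leq4.
\end{equation}
Moreover $p(R+\xi)=\xi+r(\xi)$, where $r$ is a linear combination of $\xi^2,\xi^3,\xi^4$ with coefficients bounded by $C/R$.

The spatial frequencies of $w$ are even multiples of $2\pi/\ell$, while $R$ is an odd multiple of $2\pi/\ell$. Near each end of the time axis,
\begin{equation}\label{expansion}
w(x,t)=\sum_\xi w_\xi e^{i\xi x-p(\xi)t}.
\end{equation}
Near $-\infty$ the sum is over $|\xi|<R$, where $p<0$. Near $+\infty$ it is over $|\xi|>R$, where $p>0$. Thus $|w(t)|_{L^2(0,\ell)}$ decays exponentially at both ends.

Write $z=(x,t)$ and $\Gamma(z):=(2\pi)^{-1}e^{-|z|^2/2}$. We introduce the envelope $b$ of $w$ and the Cauchy--Riemann operator $\cD$:
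\begin{equation*}
y:=e^{-iRx}w,\qquad b:=\Gamma*y,\qquad\cD:=\partial_t-i\partial_x.
\end{equation*}
The convolution is taken in $\R^2$, and $b$ is a smooth function on the cylinder $Z:=(\R/\ell\Z)\times\R$. For $0<\theta\leq1$ we measure the size of $w$ near $z$ by
\begin{equation*}
m(z):=|\omega_zw|_{L^2(\R^2)},\qquad\omega_z(\zeta):=\exp\bigl(-\theta(1+|\zeta-z|^2)^{1/2}\bigr).
\end{equation*}
Note that $m(z')\leq e^{|z-z'|}m(z)$.

\begin{Lemma}\label{envelope}
There is an absolute constant $\theta$ such that, if $R_0$ is large and $\eta=\eta(L,M,k)$ is small, then for all $z$
\begin{equation}\label{three}
|\nabla b(z)|\leq Cm(z),\qquad|\cD b(z)|\leq\frac CR\,m(z),\qquad m(z)\leq C|\omega_zb|_{L^2(\R^2)}.
\end{equation}
The constant $C$ does not depend on $R_0$.
\end{Lemma}

\begin{proof}
Until $\theta$ is fixed, all constants are independent of it. By (\ref{growth}) and $\eta\leq1$ we have $|w(t_i-)|_{L^2(0,\ell)}\leq K|w(t)|_{L^2(0,\ell)}$ for $t_i-1<t<t_i$. The function $\sum_{j\in\Z}\omega_z(x+j\ell,t)^2$ varies at most by the factor $e^{2(\ell+1)}$ on $[0,\ell]\times[t_i-1,t_i]$. Hence $|\omega_z(\cdot,t_i)J_i|_{L^2(\R)}\leq K\eta\,m(z)$, and we choose $\eta$ so that
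\begin{equation}\label{jumps}
|\omega_z(\cdot,t_i)J_i|_{L^2(\R)}\leq m(z)/R,\qquad i=1,2.
\end{equation}

The derivatives of $\Gamma$ up to order four are bounded by $Ce^{-2|z|}$, so the first inequality in (\ref{three}) follows from the Cauchy--Schwarz inequality. By (\ref{weq}),
\begin{equation*}
\cD b=-(r(D)\Gamma)*y-(\Gamma_x+iR\Gamma)*(\tilde ay)+\sum_{j=1}^2\Gamma*\bigl(e^{-iRx}J_j\,\delta(t-t_j)\bigr).
\end{equation*}
The second inequality follows in the same way, using the bounds on $r$ and $\tilde a$ and (\ref{jumps}).

For the third one, write $\omega:=\omega_z$ and $W:=\omega w$. The derivatives of $\omega$ of orders one to four are bounded by $C\theta\omega$. By Leibniz' formula,
\begin{multline*}
W_t+p(D)W=\omega_tw-\sum_{j=1}^4\frac{(-1)^j}{j!}\,p^{(j)}(D)(wD^j\omega)\\
-(\tilde aW)_x+\tilde a\omega_xw+\sum_{j=1}^2\omega J_j\,\delta(t-t_j).
\end{multline*}
Let $\widehat W(\xi,\tau)$ be the unitary Fourier transform of $W$. Set $B:=[R-1,R+1]\times[-1,1]$, and let $B'$ be the complement of $B\cup(-B)$. By (\ref{symbol}), $|i\tau+p(\xi)|\geq cq(\xi)$ on $B'$. In particular, for each $\xi$ the integral of $|i\tau+p(\xi)|^{-2}$ over $\{\tau\mid(\xi,\tau)\in B'\}$ is at most $C$. We transform the equation and divide by $i\tau+p(\xi)$. Using (\ref{symbol}), (\ref{jumps}) and $|\xi|\leq Rq(\xi)$, we find
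\begin{equation*}
|\widehat W|_{L^2(B')}\leq C(\theta+R^{-1})\,m(z).
\end{equation*}
Since $W$ is real,
\begin{equation*}
|\widehat W|_{L^2(-B)}=|\widehat W|_{L^2(B)}\leq C|\Gamma*(\omega y)|_{L^2(\R^2)}.
\end{equation*}
Finally,
\begin{equation*}
|\Gamma*(\omega y)-\omega b|\leq\bigl((e^{\theta|\cdot|}-1)\Gamma\bigr)*|W|,
\end{equation*}
and the right hand side has $L^2$-norm at most $C\theta m(z)$. Altogether
\begin{equation*}
m(z)\leq C|\omega b|_{L^2(\R^2)}+C(\theta+R^{-1})\,m(z).
\end{equation*}
We fix $\theta$ small and take $R_0$ large, so that the last term is absorbed.
\end{proof}

Next we solve the Cauchy--Riemann equation on the cylinder. This step is responsible for the logarithm in Hypothesis \ref{hyp2}. Recall that, by Plancherel's theorem, a function $\psi\in L^2(Z)$ with $\cD\psi\in L^2(Z)$ belongs to $H^1(Z)$, and
\begin{equation}\label{planch}
|\nabla\psi|_{L^2(Z)}=|\cD\psi|_{L^2(Z)}.
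\end{equation}

\begin{Lemma}\label{dbar}
For $g\in L^\infty(Z)$ there is a continuous $\phi\in H^1_{\rm loc}(Z)$ with $\cD\phi=g$ and
\begin{equation}\label{loglip}
|\phi(z)-\phi(z')|\leq C|g|_{L^\infty}(\log\ell)(1+|z-z'|).
\end{equation}
The $L^2$-norms of $\nabla\phi$ on unit discs are uniformly bounded.
\end{Lemma}

\begin{proof}
Identify $z$ with $x+it$. Then $\cD=-2i\partial_{\bar z}$, and $E(z):=\frac i{2\ell}\cot(\pi z/\ell)$ is a fundamental solution of $\cD$ on $Z$. For $|x|\leq\ell/2$,
\begin{equation*}
|E(z)|\leq C(|z|^{-1}+\ell^{-1}),\qquad|E'(z)|\leq C|z|^{-2}e^{-|z|/\ell}.
\end{equation*}
Let $|z-z'|\leq1$. Using the first bound within distance two of $z$ and the second one elsewhere, we get
\begin{equation*}
\int_Z|E(z-\zeta)-E(z'-\zeta)|\,d\zeta\leq C\log\ell.
\end{equation*}
Therefore $\phi(z):=\int_Z(E(z-\zeta)-E(-\zeta))g(\zeta)\,d\zeta$ is well defined and continuous, solves $\cD\phi=g$, and satisfies (\ref{loglip}). For the last assertion, apply (\ref{planch}) to the product of $\phi-\phi(z)$ with a cut-off function centered at $z$.
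\end{proof}

The decay rates in (\ref{expansion}) can be as small as $1/\ell$, which is much less than $1/R$. We therefore need better information at the two ends.

\begin{Lemma}\label{ends}
Let $R_0$ be large. For each end of $Z$ there is $\mu>0$ such that $|b|+|\nabla b|=O(e^{-\mu|t|})$ at that end, and either $\mu\geq R^{-1/2}$ or $|\cD b|\leq\frac\mu2|b|$ near that end.
\end{Lemma}

\begin{proof}
Let $\mu$ be the least value of $|p(\xi)|$ among the frequencies with $w_\xi\neq0$ in (\ref{expansion}), and let $\mu:=1$ if there are none. Convolution with $\Gamma$ turns exponential bounds in $L^2(0,\ell)$ into the same bounds in $C^1$. This proves the first assertion.

Suppose that $\mu<R^{-1/2}$. All the numbers $|\xi|$ in (\ref{expansion}) lie on the same side of $R$, and $p$ is strictly increasing on $[R-1,R+1]$. By (\ref{symbol}), the value $\mu$ is then attained at exactly one pair $\pm\xi$, where $\xi=R+d$ and
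\begin{equation*}
2\pi/\ell\leq|d|\leq C\mu\leq1.
\end{equation*}
The other terms decay strictly faster. Since $\Gamma*e^{i\nu x-st}=e^{(s^2-\nu^2)/2}e^{i\nu x-st}$, we have
\begin{equation*}
b=b_0e^{-p(\xi)t}\left(e^{idx}+b_1e^{-i(2R+d)x}+o(1)\right),
\end{equation*}
where $b_0\neq0$, $|b_1|=e^{-2R(R+d)}\leq e^{-R^2}$, and the remainder tends to zero uniformly in $x$ together with its gradient. Now $\cD e^{i\nu x-st}=(\nu-s)e^{i\nu x-st}$ and $|d-p(\xi)|=|r(d)|\leq C\mu/R$. Hence, near the end in question,
\begin{equation*}
|\cD b|\leq C\bigl(\mu/R+Re^{-R^2}\bigr)|b|.
\end{equation*}
By (\ref{param}), $\mu\geq c/\ell\geq ce^{-R}$. So the factor on the right is at most $\mu/2$ if $R_0$ is large.
\end{proof}

\begin{proof}[Proof of Proposition \ref{nocross}]
Suppose that $w\neq0$, so that $m>0$ everywhere. For $0<\sigma\leq1$ set
\begin{equation*}
Y:=\{z\in Z\mid|b(z)|<\sigma m(z)\}.
\end{equation*}
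Define $g:=0$ on $Y$ and $g:=\cD b/b$ outside $Y$. By (\ref{three}), $|g|\leq C/(\sigma R)$. Let $\phi$ be given by Lemma \ref{dbar}. If $R_0$ is large in terms of $\sigma$, then (\ref{param}) yields
\begin{equation}\label{slow}
|g|\leq\tfrac12R^{-1/2},\qquad|\phi(z)-\phi(z')|\leq\tfrac\theta2(1+|z-z'|).
\end{equation}

Set $\psi:=e^{-\phi}b$. We claim that $\psi\in H^1(Z)$. In both cases of Lemma \ref{ends} we have $|g|\leq\mu/2$ near the corresponding end. The time derivative of the spatial mean of $\phi$ is the spatial mean of $g$, and by (\ref{slow}) $\phi$ differs from its spatial mean by a bounded function. So $|\phi|\leq\mu|t|/2+O(1)$ at that end. The claim follows from the decay of $b$ and $\nabla b$ and the last assertion of Lemma \ref{dbar}.

Outside $Y$ we have $\cD\psi=0$ almost everywhere, while on $Y$ we have $\cD\psi=e^{-\phi}\cD b$. Fix $z\in Y$. Regard $\psi$ as a periodic function on $\R^2$, let $B_s$ be the disc of radius $s$ centered at $z$, and let $\psi_0$ be the mean of $\psi$ on $B_\sigma$. The first inequality in (\ref{three}) gives $|b|\leq C\sigma m(z)$ on $B_\sigma$. Thus
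\begin{equation*}
|\psi_0|\leq C\sigma|e^{-\phi(z)}|\,m(z).
\end{equation*}
By Poincar\'e's inequality,
\begin{equation*}
\int_{B_j}|\psi-\psi_0|^2\leq C\sigma^{-2}j^4\int_{B_j}|\nabla\psi|^2,\qquad j=1,2,\dots
\end{equation*}
Multiplying by $e^{-\theta(j-1)}$ and summing, we obtain
\begin{equation*}
\int_{\R^2}e^{-\theta|\zeta-z|}|\psi(\zeta)-\psi_0|^2\,d\zeta\leq C\sigma^{-2}I(z),
\end{equation*}
where $I(z):=\int_{\R^2}e^{-\theta|\zeta|/2}|\nabla\psi(z+\zeta)|^2\,d\zeta$. The third inequality in (\ref{three}) and (\ref{slow}) now give
\begin{align*}
|e^{-\phi(z)}|\,m(z)&\leq C\Bigl(\int_{\R^2}e^{-\theta|\zeta-z|}|\psi(\zeta)|^2\,d\zeta\Bigr)^{1/2}\\
&\leq C\sigma|e^{-\phi(z)}|\,m(z)+C\sigma^{-1}I(z)^{1/2}.
\end{align*}
Here $C$ depends neither on $\sigma$ nor on $R_0$. We fix $\sigma$ so that $C\sigma\leq1/2$. By the second inequality in (\ref{three}), we then have $|\cD\psi|^2\leq CR^{-2}I$ almost everywhere on $Z$. Integrating and using (\ref{planch}), we arrive at
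\begin{equation*}
|\nabla\psi|_{L^2(Z)}^2\leq CR^{-2}|\nabla\psi|_{L^2(Z)}^2.
\end{equation*}
For large $R_0$ this forces $\psi$ to be constant, hence zero. Then $b=0$, and $m=0$ by (\ref{three}). This is a contradiction.
\end{proof}

\section{Dimension of inertial manifolds}

We now assume Hypotheses \ref{hyp1} and \ref{hyp2}, and we fix $\eta$ as in Proposition \ref{nocross}. Consider all solutions $v$ of (\ref{lin}), on all intervals $[0,T]$ with $T\geq0$ and with all admissible coefficients. We define the cones of \emph{slow} and of \emph{fast} vectors by
\begin{equation*}
\mathcal S:=\{v(T)\mid v(0)\in PX\},\qquad\mathcal F:=\{v(0)\mid v(T)\in QX\}.
\end{equation*}
In particular $PX\subset\mathcal S$ and $QX\subset\mathcal F$. The second part of the next lemma uses an idea of Ma\~n\'e \cite{Ma}: a transversality which survives small perturbations forces one family of solutions to dominate the other.

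\begin{Lemma}\label{domination}\
\begin{enumerate}
\item If $s\in\overline{\mathcal S}$ and $g\in\mathcal F$, then $\eta|s|_{L^2}\leq|s-g|_{L^2}$.
\item Let $e$ and $v$ solve (\ref{lin}) on $[0,T]$ with the same admissible coefficient. Assume that $e(0)\in PX$, $v(T)\in QX$ and $|e(0)|_{L^2}=|v(0)|_{L^2}=1$. Then
\begin{equation*}
|e(t)|_{L^2}\geq\tfrac12\eta^2|v(t)|_{L^2},\qquad0\leq t\leq T.
\end{equation*}
\end{enumerate}
\end{Lemma}

\begin{proof}
With $a=0$, a solution starting in $PX$ can be continued to all earlier times inside $PX$. Likewise, a solution ending in $QX$ can be continued to all later times inside $QX$.

In (1) we may assume that $s\in\mathcal S$. If the inequality fails, then $s\neq0$. We follow a solution from $PX$ to $s$, jump to $g$, and follow a solution from $g$ to $QX$. This is a nonzero $\eta$-transition, which is impossible.

Suppose that (2) fails at some time $t_2$; necessarily $t_2>0$. At that time $|e+\eta v|_{L^2}\geq\frac\eta2|v|_{L^2}$, and so $|e|_{L^2}\leq\eta|e+\eta v|_{L^2}$. The function equal to $e$ for $t<0$, to $e+\eta v$ for $0<t<t_2$ and to $\eta v$ for $t>t_2$ is again a nonzero $\eta$-transition.
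\end{proof}

We can now turn the contraction of volumes into decay of single solutions.

\begin{Prop}\label{squeeze}
Set $\gamma:=k^4/100$. If $v$ solves (\ref{lin}) on $[0,T]$ with an admissible coefficient and $v(T)\in QX$, then
\begin{equation*}
|v(t)|_{L^2}\leq2\eta^{-2}e^{-\gamma t}|v(0)|_{L^2},\qquad0\leq t\leq T.
\end{equation*}
\end{Prop}

\begin{proof}
We may assume that $|v(0)|_{L^2}=1$. Let $e_1,\dots,e_N$ solve the same equation, with an orthonormal basis of $PX$ as initial data. Consider the volume
\begin{equation*}
G(t):=\bigl(\det(\langle e_i(t),e_j(t)\rangle_{L^2})_{ij}\bigr)^{1/2}.
\end{equation*}
It is the product of the singular values of the solution operator restricted to $PX$. By Lemma \ref{domination}(2),
\begin{equation}\label{below}
G(t)\geq\bigl(\tfrac12\eta^2|v(t)|_{L^2}\bigr)^N.
\end{equation}

For the upper bound we argue as in \cite[Section 4]{Pr}. As long as $G>0$, it is locally absolutely continuous and
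\begin{equation*}
G'(t)=-G(t)\sum_{i=1}^N\mathfrak a(t;\phi_i,\phi_i)\quad\text{for a.e. }t,
\end{equation*}
where $\phi_1,\dots,\phi_N$ is an orthonormal basis of the span of the $e_i(t)$. If $G$ vanishes at some time, it remains zero. The min-max principle for $\partial_x^4$ gives
\begin{equation*}
\sum_{i=1}^N|\partial_x^2\phi_i|_{L^2}^2\geq2\sum_{j=1}^n\Bigl(\frac{2\pi j}L\Bigr)^4\geq\frac N5\Bigl(\frac{2\pi n}L\Bigr)^4\geq\frac N5\Bigl(\frac{2k}3\Bigr)^4.
\end{equation*}
Also $M^{4/3}\leq C_*^{-4/3}k^4$. If $C_*$ is large, (\ref{split}) therefore shows that $\sum_i\mathfrak a(t;\phi_i,\phi_i)\geq N\gamma$. Hence $G(t)\leq e^{-N\gamma t}$. We compare this with (\ref{below}) and take $N$th roots.
\end{proof}

The manifold is obtained by Hadamard's graph transform, as in \cite{MS}, with $\mathcal S$ and $\mathcal F$ in the place of the usual quadratic cones.

\begin{Theorem}\label{general}
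Assume Hypotheses \ref{hyp1} and \ref{hyp2}. There is a globally Lipschitz map $\Phi\colon PX\to QX$ whose graph $\cM:=\{p+\Phi(p)\mid p\in PX\}$ has the following properties:
\begin{enumerate}
\item for every $t\geq0$, $S(t)$ is a bi-Lipschitz map of $\cM$ onto itself;
\item for every $u_0\in X$ there is $y\in\cM$ such that
\begin{equation*}
|S(t)u_0-S(t)y|_{L^2}\leq4\eta^{-3}e^{-\gamma t}|u_0|_{L^2},\qquad t\geq0;
\end{equation*}
\item $\cM$ contains every bounded set $\mathcal I$ such that $S(t)\mathcal I=\mathcal I$ for all $t\geq0$.
\end{enumerate}
In particular, equation (\ref{prep}) has an inertial manifold of dimension at most
\begin{equation}\label{dimgeneral}
CLM^{1/3}\log^{2/3}(ML).
\end{equation}
\end{Theorem}

\begin{proof}
Set $\cM_t:=S(t)PX$. Let $v$ be the difference of two solutions of (\ref{prep}) starting in $PX$. Then $v(t)\in\mathcal S$, and Lemma \ref{domination}(1) with $g=Qv(t)$ gives
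\begin{equation}\label{cone}
\eta|v(t)|_{L^2}\leq|Pv(t)|_{L^2}.
\end{equation}
Applying $P$ to (\ref{lin}) we deduce that $|Pv_t|_{L^2}\leq K|Pv|_{L^2}$. Hence
\begin{equation}\label{back}
|Pv(t+s)|_{L^2}\geq e^{-Ks}|Pv(t)|_{L^2},\qquad s,t\geq0.
\end{equation}
So the continuous map $PS(t)\colon PX\to PX$ is injective and has closed range. By invariance of domain it is onto. Together with (\ref{cone}), this shows that $\cM_t$ is the graph of a map $\Phi_t\colon PX\to QX$ with Lipschitz constant at most $1/\eta$. Since $f$ is bounded and $\|e^{-As}Q\partial_x\|\leq Cs^{-1/4}e^{-k^4s/4}$, the variation of constants formula gives $|\Phi_t(p)|_{L^2}\leq K$ for all $t$ and $p$.

Let $t'>t$ and $p\in PX$. We can write
\begin{equation*}
p+\Phi_t(p)=S(t)p_1,\qquad p+\Phi_{t'}(p)=S(t)y_1,
\end{equation*}
with $p_1\in PX$ and $y_1\in\cM_{t'-t}$. Then $g:=y_1-p_1$ belongs to $\mathcal F$, and $|Qg|_{L^2}\leq K$. Lemma \ref{domination}(1) with $s=Pg$ gives $|g|_{L^2}\leq K$. By Proposition \ref{squeeze},
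\begin{equation*}
|\Phi_{t'}(p)-\Phi_t(p)|_{L^2}\leq Ke^{-\gamma t}.
\end{equation*}
Thus $\Phi_t$ converges uniformly to a Lipschitz map $\Phi$.

From $S(s)\cM_t=\cM_{t+s}$ we get $S(s)\cM\subset\cM$. Inequalities (\ref{cone}) and (\ref{back}) pass to the limit, so they hold for differences of solutions on $\cM$. Invariance of domain then gives $S(s)\cM=\cM$. In view of (\ref{growth}), this proves (1).

Let $u_0\in X$ and $T>0$. By (1) there is $y_T\in\cM$ with $PS(T)y_T=PS(T)u_0$, so that $y_T-u_0\in\mathcal F$. Since $S(t)0=0$, we have $\cM_t\subset\mathcal S$ and $\cM\subset\overline{\mathcal S}$. Lemma \ref{domination}(1) gives $\eta|y_T|_{L^2}\leq|u_0|_{L^2}$. By Proposition \ref{squeeze}, the inequality in (2) holds for $y_T$ and $0\leq t\leq T$. Closed bounded subsets of $\cM$ are compact, so we can let $T\to\infty$ along a sequence and obtain (2).

By (2), every point of $\mathcal I=S(t)\mathcal I$ is within $O(e^{-\gamma t})$ of the closed set $\cM$. This gives (3). Finally, (\ref{dimgeneral}) follows from Remark \ref{choice}.
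\end{proof}

\section{Estimate of $|\cA|_{L^\infty}$}

To apply Theorem \ref{general} to (\ref{ks}) we need a bound for $|\cA|_{L^\infty}:=\sup_{u\in\cA}|u|_{L^\infty}$. As in \cite{GO}, we compare large solutions with those of the inviscid Burgers equation. The device of weighting the energy by a function of the potential comes from \cite{DOW,GO}. The last step is suggested by the logarithmic velocity bounds for forced Hamilton--Jacobi equations in \cite{KKS}.

We begin with two local lemmas on smooth solutions of
\begin{equation}\label{hj}
h_t+\tfrac12u^2+\alpha u_x+\beta u_{xxx}=0,\qquad u=h_x,
\end{equation}
where $0<\beta\leq1$ and $0\leq\alpha\leq\beta^{1/2}$. Let $v$ satisfy $v_t+vv_x=0$ and $v_{xx}=0$, and set $w:=u-v$. Then $w_t+(vw+w^2/2)_x+\alpha w_{xx}+\beta w_{xxxx}=0$. For a $C^2$ weight $\Psi$ with compact support in $x$, it follows that
\begin{multline}\label{energy}
\frac d{dt}\int\tfrac12\Psi w^2\,dx=\int\Bigl(\tfrac12(\Psi_t+v\Psi_x-v_x\Psi)w^2+\tfrac13\Psi_xw^3\\
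-\alpha\Psi ww_{xx}-\beta(\Psi w)_{xx}w_{xx}\Bigr)dx.
\end{multline}

On intervals of length between $10$ and $24$ one has $|w|_{H^1}^2\leq C|w|_{L^2}|w|_{H^2}$ and $|w|_{L^\infty}^2\leq C|w|_{L^2}^{3/2}|w|_{H^2}^{1/2}$. Consider the product of such an interval with a time interval of length at most two, and suppose that $\sup_t\int w^2+\beta\iint w_{xx}^2\leq E$ there. H\"older's inequality in time gives
\begin{equation}\label{interp}
\begin{gathered}
\beta\iint(w^2+w_x^2)\leq C\Bigl(\beta E\iint w^2\Bigr)^{1/2},\\
\beta\iint w^2(w^2+w_x^2)\leq C\beta^{1/4}E^2,\qquad\beta\iint w^6\leq C\beta^{1/2}E^3.
\end{gathered}
\end{equation}
We write $\Omega_s:=[-6s,6s]\times[-s,0]$. Constants denoted by $C_B$ depend only on the number $B$ below.

\begin{Lemma}\label{local}
Let $h$ solve (\ref{hj}) on $\Omega_2$. Assume that $\iint_{\Omega_2}u^2\leq B$ and that $\min_{|x|\leq1}|h(x,t)|\leq B$ for $-2\leq t\leq0$. Then
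\begin{equation*}
\sup_{\Omega_1}|h|+\sup_{-1\leq t\leq0}\int_{-6}^6u^2\,dx+\beta\iint_{\Omega_1}u_{xx}^2\leq C_B.
\end{equation*}
\end{Lemma}

\begin{proof}
For $1\leq s\leq2$ set
\begin{equation*}
E(s):=1+\sup_{-s\leq t\leq0}\int_{-6s}^{6s}u^2\,dx+\iint_{\Omega_s}\bigl(|u|^3+\beta u_{xx}^2\bigr).
\end{equation*}
Then $|h|\leq C_BE(s)^{1/2}$ on $\Omega_s$. Let $1\leq s<s+2d\leq2$ and write $E:=E(s+2d)$. We use cut-off functions $0\leq\zeta\leq1$ whose derivatives of order $j\leq2$ are bounded by $Cd^{-j}$.

First let $\zeta=1$ on $\Omega_s$ and $\zeta=0$ near the bottom and the lateral sides of $\Omega_{s+d}$. We use (\ref{energy}) with $v=0$ and $\Psi=\zeta$. Since $|\alpha uu_{xx}|\leq\frac12\beta u_{xx}^2+\frac12u^2$, the first inequality in (\ref{interp}) gives
\begin{equation}\label{step1}
E(s)\leq C_Bd^{-2}\Bigl(E^{3/4}+\iint_{\Omega_{s+d}}|u|^3\Bigr).
\end{equation}

Next let $\zeta$ be adapted in the same way to $\Omega_{s+d}$ and $\Omega_{s+2d}$. With $v=0$ and $\Psi=\zeta h$, equations (\ref{energy}) and (\ref{hj}) give
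\begin{multline*}
\frac d{dt}\int\tfrac12\zeta hu^2=\int\Bigl(\tfrac1{12}\zeta u^4+h\bigl(\tfrac12\zeta_tu^2+\tfrac13\zeta_xu^3\bigr)+\tfrac\alpha6\zeta_xu^3-\alpha\zeta huu_{xx}\\
+\beta\bigl(\tfrac12(\zeta u^2)_x-h(\zeta u)_{xx}-2u(\zeta u)_x-\zeta uu_x\bigr)u_{xx}\Bigr).
\end{multline*}
We integrate in time. By the bound on $h$, the Cauchy--Schwarz inequality and the first two inequalities in (\ref{interp}), every term except $\iint\zeta u^4/12$ is bounded by $C_Bd^{-2}E^{3/2}$. Therefore
\begin{equation*}
\iint_{\Omega_{s+d}}|u|^3\leq\Bigl(B\iint_{\Omega_{s+d}}u^4\Bigr)^{1/2}\leq C_Bd^{-1}E^{3/4}.
\end{equation*}
With (\ref{step1}) this yields $E(s)\leq C_Bd^{-3}E(s+2d)^{3/4}$. For $s_j:=2-2^{-j}$ we get $E(s_j)\leq C_B8^jE(s_{j+1})^{3/4}$. Since $E(2)<\infty$, iteration gives
\begin{equation*}
E(1)\leq\prod_{j\geq0}(C_B8^j)^{(3/4)^j},
\end{equation*}
and the product converges.
\end{proof}

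The function
\begin{equation*}
\varphi(x,t):=\frac38-\frac{x^2}{1-2t},\qquad t\leq0,
\end{equation*}
solves $\varphi_t+\varphi_x^2/2=0$. It serves as an approximate barrier for (\ref{hj}).

\begin{Lemma}\label{barrier}
In addition to the assumptions of Lemma \ref{local}, suppose that $h(x,-1)\geq\varphi(x,-1)$ for $|x|\leq5$, and that $h(\pm5,t)>\varphi(\pm5,t)$ for $-1\leq t\leq0$. Then $h\geq\varphi-C_B\beta^{1/40}$ on $[-5,5]\times[-1,0]$.
\end{Lemma}

\begin{proof}
Set $g:=h-\varphi$, $v:=\varphi_x$ and $w:=g_x$. Then $-2\leq v_x\leq0$ and
\begin{equation*}
g_t+vg_x=-\tfrac12w^2-\alpha u_x-\beta w_{xxx}.
\end{equation*}
Let $\Theta(g):=g_-^3$, where $g_-:=\max\{-g,0\}$, and let $F(t):=\frac12\int_{-5}^5\Theta(g)w^2\,dx$. The weight $\Theta(g)$ vanishes near $x=\pm5$, and $F(-1)=0$. We use (\ref{energy}) and integrate the term with $w_{xxx}$ by parts:
\begin{multline*}
F'=\int\Bigl(\Theta'\bigl(\tfrac1{12}w^4-\tfrac\alpha2w^2u_x\bigr)-\Theta\bigl(\tfrac12v_xw^2+\alpha ww_{xx}+\beta w_{xx}^2\bigr)\\
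-\beta\bigl(2\Theta'ww_x+\tfrac12\Theta''w^3\bigr)w_{xx}\Bigr)dx.
\end{multline*}
Since $\Theta'\leq0$ and $\alpha^2\leq\beta$, the first term of the integrand is at most $\frac34\beta|\Theta'|u_x^2$, and the second is at most $\frac54\Theta w^2$. By Lemma \ref{local}, $|g|\leq C_B$, and (\ref{interp}) holds for $u$ and for $w$ with $E=C_B$. Thus
\begin{equation*}
F'\leq\tfrac52F+C_B\,\beta\int\bigl(u_x^2+(|ww_x|+|w|^3)|w_{xx}|\bigr)dx,
\end{equation*}
and the time integral of the last term is at most $C_B\beta^{1/8}$. By Gronwall's lemma, $F\leq C_B\beta^{1/8}$. Finally,
\begin{equation*}
g_-^{5/2}\leq\tfrac52\int_{-5}^5g_-^{3/2}|w|\,dx\leq CF^{1/2}\leq C_B\beta^{1/16}.\qedhere
\end{equation*}
\end{proof}

For a Lipschitz function $g$ on $\R$ and $s>0$ we use the Hopf--Lax operator
\begin{equation*}
(\cT_sg)(x):=\min_{y\in\R}\Bigl(g(y)+\frac{(x-y)^2}{2s}\Bigr).
\end{equation*}
These operators form a semigroup, preserve order, commute with the addition of constants and do not increase Lipschitz constants. Moreover $\cT_sg-x^2/(2s)$ is concave, and
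\begin{equation}\label{hl}
g-\tfrac s2(\Lip g)^2\leq\cT_sg\leq g.
\end{equation}

By a \emph{full solution} we mean a solution on $\R^2$ of
\begin{equation*}
u_t+u_{xxxx}+\kappa u_{xx}+uu_x=0,\qquad\text{for some }0<\kappa\leq1,
\end{equation*}
which is periodic in $x$ with zero mean and is bounded with all its derivatives. Each point of $\cA$ lies on a full solution with $\kappa=1$. If $u$ is a full solution and $0<r\leq1$, then so is
\begin{equation}\label{scaling}
u^r(x,t):=r^3u(rx,r^4t),
\end{equation}
with $\kappa r^2$ in the place of $\kappa$. A full solution has a potential $h$, periodic in $x$, which solves (\ref{hj}) with $\alpha=\kappa$ and $\beta=1$.

Fix an even $\chi_0\in C_c^\infty(]-1,1[)$ such that $\chi:=\chi_0^6$ has integral one. Then $|\chi'|+|\chi'''|\leq C\chi^{1/2}$. With convolutions in $x$, set
\begin{equation*}
H:=\chi*h,\qquad V:=\chi*u^2-H_x^2,\qquad W(t):=\cT_1H(t).
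\end{equation*}
We have $V(x)=\int\chi(y)(u(x-y)-H_x(x))^2dy\geq0$. As $\kappa\chi'+\chi'''$ has integral zero, $|(\kappa\chi'+\chi''')*u|\leq CV^{1/2}$. Hence, for an absolute constant $c_0$,
\begin{equation}\label{sub}
H_t+\tfrac12H_x^2+\tfrac14V\leq c_0.
\end{equation}
Integrating along straight lines and at fixed $x$, respectively, we get for $s>0$
\begin{equation}\label{sub2}
\begin{gathered}
H(t+s)\leq\cT_sH(t)+c_0s,\\
\tfrac14\int_t^{t+s}\chi*u^2\,dt'\leq H(t)-H(t+s)+c_0s.
\end{gathered}
\end{equation}

\begin{Prop}\label{hopflax}
For every full solution, every $t\in\R$ and every integer $\nu\geq1$,
\begin{equation*}
|W(t)-\cT_\nu W(t-\nu)|\leq C\nu.
\end{equation*}
\end{Prop}

\begin{proof}
By iteration it suffices to treat $\nu=1$. From (\ref{sub2}) we have $W(t)\leq\cT_1W(t-1)+c_0$. For the opposite inequality we bound the supremum of
\begin{equation}\label{defect}
T\bigl(\cT_{2T}H(t-T)-\cT_TH(t)\bigr)(x),\qquad0<T\leq1,\quad(x,t)\in\R^2,
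\end{equation}
by an absolute constant. The supremum is finite, because $\cT_{2T}\leq\cT_T$ and $H_t$ is bounded. Suppose that it equals $\rho^2$, where $\rho\geq1$ and $\rho^2\geq c_0$. We derive a contradiction when $\rho$ is large.

Choose $(T,x_1,t_0)$ at which (\ref{defect}) is at least $\rho^2/2$. Let $x_0$ be a minimizer for $(\cT_TH(t_0))(x_1)$, and let $\xi:=(x_1-x_0)/T$. Define
\begin{equation*}
\tilde h(x,t):=\frac T{\rho^2}\Bigl(h(x_0+\rho x+\xi Tt,\,t_0+Tt)-\xi\rho x-\tfrac12\xi^2Tt-H(x_0,t_0)\Bigr),
\end{equation*}
and define $\tilde H$ by the same formula with $H$ in the place of $h$. Then $\tilde h$ solves (\ref{hj}) with $\alpha=\kappa T/\rho^2$ and $\beta=T/\rho^4$, and $\tilde H$ is the convolution of $\tilde h$ with $\rho\chi(\rho\,\cdot)$. The left hand side of (\ref{sub}) is multiplied by $T^2/\rho^2$ under this change. So (\ref{sub2}) holds for $\tilde H$, with the new kernel and with $c_0$ replaced by one. Completing the square, we also find
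\begin{multline*}
(\cT_s\tilde H(t))(x)=\frac T{\rho^2}\Bigl(\bigl(\cT_{sT}H(t_0+Tt)\bigr)\bigl(x_0+\rho x+\xi T(t+s)\bigr)\\
-\xi\rho x-\tfrac12\xi^2T(t+s)-H(x_0,t_0)\Bigr).
\end{multline*}
By the choice of $x_0$, $x_1$ and the definition of $\rho$, this implies
\begin{gather}
\tilde H(0,0)=(\cT_1\tilde H(0))(0)=0,\qquad(\cT_2\tilde H(-1))(0)\geq\tfrac12,\label{norm1}\\
\cT_1\tilde H(t-\tfrac12)\leq\cT_{1/2}\tilde H(t)+2,\qquad t\in\R.\label{norm2}
\end{gather}

For $t\leq0$, (\ref{norm1}) and (\ref{sub2}) give $0\leq(\cT_{1+|t|}\tilde H(t))(0)+|t|$, that is,
\begin{equation}\label{lower}
\tilde H(x,t)\geq-|t|-\frac{x^2}{2(1+|t|)}.
\end{equation}
Six applications of (\ref{norm2}) give $(\cT_{7/2}\tilde H(-3))(0)\leq12$. So there is $y$ with $\tilde H(y,-3)+y^2/7\leq12$, and (\ref{lower}) shows that $y^2\leq840$. By (\ref{sub2}),
\begin{equation*}
\tilde H(x,t)\leq15+\tfrac12(x-y)^2,\qquad-2\leq t\leq0.
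\end{equation*}
Thus $|\tilde H|\leq C$ on $[-13,13]\times[-2,0]$. The second inequality in (\ref{sub2}), integrated in $x$, gives $\iint_{\Omega_2}\tilde h_x^2\leq C$. Also, $\tilde h(\cdot,t)$ takes the value $\tilde H(0,t)$ somewhere in $[-1,1]$. Hence Lemma \ref{local} applies to $\tilde h$ with an absolute constant $B$. In particular, for large $\rho$,
\begin{equation*}
|\tilde h-\tilde H|\leq C\rho^{-1/2}\leq\tfrac18\qquad\text{on }[-5,5]\times[-1,0].
\end{equation*}

By (\ref{norm1}), $\tilde h(x,-1)\geq\frac38-\frac{x^2}4\geq\varphi(x,-1)$ for $|x|\leq5$. By (\ref{lower}), at $x=\pm5$ and for $-1\leq t\leq0$,
\begin{equation*}
\tilde h-\varphi\geq-\frac32+\frac{25}{(1+2|t|)(2+2|t|)}>0.
\end{equation*}
Lemma \ref{barrier} gives $\tilde h(0,0)\geq\frac38-C\rho^{-1/10}$. On the other hand $\tilde h(0,0)\leq\tilde H(0,0)+\frac18=\frac18$. For large $\rho$ these are incompatible.
\end{proof}

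\begin{Prop}\label{amplitude}
The attractor of (\ref{ks}) satisfies $|\cA|_{L^\infty}\leq C\log L$.
\end{Prop}

\begin{proof}
For a full solution $u$ set $U:=\sup|u|$ and
\begin{equation*}
\Lambda:=1+\sup_t\Lip W(t),\qquad\mu(\nu):=\sup_{x,t}\frac{|W(x+\nu,t)-W(x,t)|}\nu.
\end{equation*}
Note that $\Lambda\leq1+U<\infty$.

\emph{Step 1.} Proposition \ref{hopflax} and the concavity of $\cT_\nu g-x^2/(2\nu)$ give $W(x+\nu)+W(x-\nu)-2W(x)\leq C\nu$ at every time. Equivalently,
\begin{equation*}
W(x\pm\nu)-W(x)\leq\tfrac12\bigl(W(x\pm\nu)-W(x\mp\nu)\bigr)+C\nu.
\end{equation*}
Hence $\mu(\nu)\leq\mu(2\nu)+C$. Since $W-x^2/2$ is concave, $\Lip W(t)\leq\mu(1)+1/2$. Therefore
\begin{equation}\label{descent}
\Lambda\leq\mu(2^j)+C(j+1),\qquad j=0,1,\dots
\end{equation}
If $u$ has period $L$, then $\mu(2^j)\leq2^{-j}L\Lambda$. Choosing $2L\leq2^j<4L$ we obtain $\Lambda\leq C\log L$. It remains to show that $U\leq C\Lambda$.

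\emph{Step 2.} We first show that every full solution satisfies
\begin{equation}\label{rough}
U\leq C\Lambda^6.
\end{equation}
By (\ref{sub2}), $H(t)\leq W(t-1)+C$. By Proposition \ref{hopflax} and (\ref{hl}), $H(t+1)\geq W(t+1)\geq W(t-1)-C\Lambda^2$. The second inequality in (\ref{sub2}) then shows that the integral of $u^2$ over any unit square is at most $C\Lambda^2$.

We may assume that $U\geq1$. With $r:=U^{-1/3}$, the function $u^r$ of (\ref{scaling}) has $\sup|u^r|=1$. By parabolic smoothing its first derivatives are bounded by an absolute constant. So the integral of $(u^r)^2$ over some unit square is at least $c$. That integral equals $r$ times the integral of $u^2$ over a rectangle with sides $r$ and $r^4$. Thus $c\leq Cr\Lambda^2$, which is (\ref{rough}).

\emph{Step 3.} Mark with a prime the quantities belonging to the solution (\ref{scaling}) with $r=1/2$, whose potential is $\frac14h(x/2,t/16)$. By (\ref{hl}), $|W-h|\leq U+U^2/2$, and the same holds for the rescaled solution. By (\ref{rough}),
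\begin{equation*}
\bigl|W'(x,t)-\tfrac14W(x/2,t/16)\bigr|\leq C\Lambda^{12}.
\end{equation*}
So $\mu'(\nu)\leq\Lambda/8+C\Lambda^{12}/\nu$. We use (\ref{descent}) with $\Lambda^{12}\leq2^j<2\Lambda^{12}$ and get $\Lambda'\leq\Lambda/8+C(1+\log\Lambda)$. In particular,
\begin{equation*}
\sqrt{\Lambda'}\leq\sqrt{\Lambda/8}+C.
\end{equation*}
We iterate this $i$ times, where $\Lambda\leq8^i<8\Lambda$. For the solution (\ref{scaling}) with $r=2^{-i}$, the quantity corresponding to $\Lambda$ is then bounded by an absolute constant. Applying (\ref{rough}) to that solution, we find $8^{-i}U\leq C$. Hence $U\leq C\Lambda$.
\end{proof}

\section{The Kuramoto--Sivashinsky equation: dimension of the inertial manifold}

We now go back to equation (\ref{ks}). We use the following standard facts (see \cite{CEES,Tem}): the attractor $\cA$ is Lyapunov stable in $X$, and every solution is eventually bounded in $H^1$, so that it approaches $\cA$ in $L^\infty$ as well as in $L^2$.

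\begin{Theorem}\label{main}
There is an absolute constant $C$ with the following property. For every $L\geq2\pi$ there are a wave number $k\leq C\log L$ and a globally Lipschitz graph $\cM\subset X$ over the Fourier modes $|\xi|<k$, of dimension
\begin{equation*}
N\leq CL\log L,
\end{equation*}
such that:
\begin{enumerate}
\item $\cA\subset\cM$;
\item for some neighborhood $\mathcal V$ of $\cA$ in $X$, the set $\cM\cap\mathcal V$ is positively invariant for (\ref{ks});
\item for every solution $u$ of (\ref{ks}) there is a solution $\tilde u$ of (\ref{ks}), defined for large $t$ and lying in $\cM\cap\mathcal V$, such that
\begin{equation*}
|u(t)-\tilde u(t)|_{L^2}=O(e^{-k^4t/100})\quad\text{as }t\to+\infty.
\end{equation*}
\end{enumerate}
Conversely, every Lipschitz manifold containing $\cA$ has dimension at least $L/\pi-2$.
\end{Theorem}

\begin{proof}
Set $M:=1+|\cA|_{L^\infty}$. By Proposition \ref{amplitude}, $M\leq C\log L$. Choose a bounded $f\in C^1(\R)$ with $|f'|\leq M$ and $f(s)=s^2/2$ for $|s|\leq M$. Equations (\ref{ks}) and (\ref{prep}) agree as long as $|u|_{L^\infty}\leq M$. Take $k$ as in Remark \ref{choice}, so that $k\leq C\log L$ and $N\leq CL\log L$. Let $\cM$ be given by Theorem \ref{general}. The set $\cA$ is bounded and invariant for $S(t)$, and (1) follows.

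By Theorem \ref{general}(1) with $t=1$ and the second inequality in (\ref{growth}),
\begin{equation*}
|y-y'|_{L^\infty}\leq K|y-y'|_{L^2},\qquad y,y'\in\cM.
\end{equation*}
So there is $\delta>0$ such that $|y|_{L^\infty}\leq M$ for all $y\in\cM$ within $L^2$-distance $2\delta$ of $\cA$. Let $\mathcal V$ be the set of data whose forward orbit under (\ref{ks}) stays within distance $\delta$ of $\cA$. It is a positively invariant neighborhood of $\cA$. Let $y\in\cM\cap\mathcal V$. As long as $S(t)y$ is within distance $2\delta$ of $\cA$, it solves (\ref{ks}), and hence it is within distance $\delta$. By continuity this holds for all $t\geq0$, which proves (2).

Every solution $u$ of (\ref{ks}) satisfies $|u(t)|_{L^\infty}\leq M$ from some time on, and then solves (\ref{prep}). Theorem \ref{general}(2) provides a solution $\tilde u$ of (\ref{prep}) on $\cM$ which tracks $u$ at the stated rate. It approaches $\cA$, so it enters $\mathcal V$, and from then on it solves (\ref{ks}). This proves (3).

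Finally, the linearization of (\ref{ks}) at zero has the positive eigenvalues $\xi^2-\xi^4$, where $\xi\in(2\pi/L)\Z$ and $0<|\xi|<1$. Counted with multiplicity, there are at least $L/\pi-2$ of them. The corresponding local unstable manifold is contained in $\cA$ (see \cite{He,Tem}), so the Hausdorff dimension of $\cA$ is at least $L/\pi-2$.
\end{proof}

\begin{Rem}
By Theorem \ref{main}, a point of $\cA$ is a Lipschitz function of its Fourier coefficients with $|\xi|\leq C\log L$. On $\cA$ these coefficients obey the system
\begin{equation*}
\dot p+Ap+P\partial_xf(p+\Phi(p))=0
\end{equation*}
of $O(L\log L)$ ordinary differential equations, with a globally Lipschitz vector field. The Lipschitz constant of $\Phi$ depends on $L$ through $\eta$, and we have not tried to make it small.
\end{Rem}

\end{document}
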